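\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\SS}{\operatorname{SS}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\REnd}{\operatorname{REnd}}
\newcommand{\rhom}{\operatorname{R}\!\mathcal{H}om}
\newcommand{\RG}{\operatorname{R}\!\Gamma}
\newcommand{\Dr}{\operatorname{R}\!}
\newcommand{\lra}{\longrightarrow}
\title{\textbf{Fillings of complex Lagrangian singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
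\begin{document}
\maketitle

\begin{abstract}
We consider the link of an irreducible isolated complex Lagrangian singularity of
dimension $n\geq 2$ and its real exact Lagrangian fillings with zero Maslov class.
We prove that such fillings, like Stein manifolds, have no cohomology above the middle
degree, and that they all have the same cochain algebra modulo $2$ (over $\Z$ if
$n\geq 3$ and the link is spin). This gives infinite families of Legendrian spheres
whose fillings with zero Maslov class have arbitrarily large homology and are unique
up to diffeomorphism.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{EP} Eliashberg and Polterovich proved that the standard Legendrian unknot has
only one exact Lagrangian filling. In higher dimensions one first asks which
Legendrian submanifolds of the standard contact sphere determine the topology of their
fillings. This is the Lagrangian form of the question answered for the sphere itself
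by the Eliashberg--Floer--McDuff theorem \cite{Mc}.

Several positive answers are known. Chantraine, Dimitroglou Rizell, Ghiggini and
Golovko \cite{CDGG} showed that the fillings of a Legendrian with a single Reeb chord
are contractible. Kim and Kwon \cite{KiK} obtained homological uniqueness for
index-positive Legendrians and fillings with vanishing wrapped Floer homology, and
Shahul \cite{Sh} treated fundamental groups by passing to universal covers. Ekholm and
Lekili \cite{EL} recover the cochain algebra of a filling from the
Chekanov--Eliashberg algebra, once the augmentation defined by the filling is known.
In general there is no uniqueness, even of the topology \cite{CGHS}, and many torus
links have infinitely many fillings up to Hamiltonian isotopy \cite{CG}.

Here we answer the question for the links of isolated complex Lagrangian singularities
$\Lambda\subset\C^{2n}$, of which the torus knots are examples with $n=1$. For
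$n\geq2$ and $\Lambda$ irreducible, the fillings with zero Maslov class all have the
same cochain algebra. No hypothesis is made on Reeb chords or augmentations, and
$\Lambda$ need not be normal or weighted homogeneous. The result concerns the topology
of the fillings. We do not classify them up to Hamiltonian isotopy, and we do not treat
fillings with non-zero Maslov class.

The proof uses sheaves. We put $\Lambda$ in generic position, so that microlocal
objects can be represented by sheaves on the base. This technique goes back to
Kashiwara--Kawai \cite{KK} and was carried out for perverse sheaves by Waschkies
\cite{W}. Each filling then defines a sheaf, by the method of Guillermou \cite{G}. The
main point is that near the link this sheaf does not depend on the filling. This is
analogous to the extension of morphisms of holonomic systems across subsets of
codimension two (see \cite{KV}). Since a filling is holomorphic only near its boundary,
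we prove it by Morse theory on the boundary.

The paper is arranged in the following way.

\textbf{Section 2} contains the geometry. In generic position $\Lambda$ is the graph of
the differential of a multivalued function. We determine the signs and bound the
indices of the critical points of the differences of its branches on small spheres.

In \textbf{Section 3} we construct the sheaf attached to a filling, and in
\textbf{Section 4} we compute morphisms between such sheaves.

\textbf{Section 5} is the proof of the main results. Let $Y$ be the link and let $L,L'$
be exact fillings with zero Maslov class. They have real dimension $2n$. Let $k=\F_2$,
or let $k=\Z$ if $n\geq3$ and $Y$ is spin. We show (Theorems \ref{vanishing} and
\ref{uniqueness}) that $\pi_1(Y)\to\pi_1(L)$ is surjective, that
$$ H^j(L;V)=0\qquad (j>n) $$
for every local system $V$ of $k$-modules, and that there is an equivalence of dg
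algebras
$$ C^*(L;k)\simeq C^*(L';k) $$
compatible with restriction to $Y$. For highly connected fillings we deduce
uniqueness of the homotopy type, and of the diffeomorphism type when
$n\equiv0,4,6\pmod 8$.

\textbf{Section 6} gives examples. To every isolated hypersurface singularity, with
Milnor number $\mu$, we attach a complex Lagrangian singularity and an explicit filling
of its link. For $n\geq3$ all its exact fillings with zero Maslov class are homotopy
equivalent to a bouquet of $3\mu$ spheres of dimension $n$.

\textbf{Appendix A} states the results of microlocal sheaf theory that we need.

\section{Lagrangian singularities in generic position}

\subsection{Notations}

Fix $n\geq2$. Let $X=\C^n$, let $(x;\xi)$ be the coordinates on $T^*X=\C^{2n}$, and let
$\pi:T^*X\to X$ be the projection. Set $\alpha=\sum\xi_idx_i$. We identify $T^*X$ with
the real cotangent bundle in such a way that the real Liouville form is $\Re\alpha$.

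Throughout, $\Lambda$ is an irreducible germ at $0$ of a complex analytic Lagrangian
subvariety of $T^*X$, smooth outside $0$. Let $B_\delta\subset\C^{2n}$ be the closed
ball of radius $\delta$. We always take $\delta$ sufficiently small, depending only on
$\Lambda$. The link $Y=\Lambda\cap\partial B_\delta$ is then a closed connected
manifold of dimension $2n-1$.

\begin{defi}
A \textbf{filling} of $Y$ is a compact real submanifold $L\subset B_\delta$ of
dimension $2n$ such that
\begin{itemize}
\item[(i)] $\partial L=Y$ and $L$ coincides with $\Lambda$ near $\partial B_\delta$,
\item[(ii)] $\Re\alpha|_L$ is exact.
\end{itemize}
It is \textbf{graded} if its Maslov class vanishes.
\end{defi}

A filling has no closed component, by Gromov's theorem \cite{Gr}, so it is connected.
A graded filling is orientable.

\begin{remark}\label{legendrian}
Suppose that $\Lambda$ is invariant under a diagonal action of $\C^\times$ with
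positive weights, for which $d\alpha$ is homogeneous. A multiple of the Euler vector
field is then a Liouville field tangent to $\Lambda$ and transverse to
$\partial B_\delta$. Hence $Y$ is a Legendrian submanifold of the standard contact
sphere $S^{4n-1}$, and our fillings are its exact Lagrangian fillings in the usual
sense.
\end{remark}

\subsection{Generic position}

The projectivized tangent cone of $\Lambda$ has dimension $n-1$, and the symplectic
group acts transitively on $\mathbb{P}^{2n-1}$. So a general Lagrangian subspace meets
the tangent cone only at $0$. We make a linear symplectic change of coordinates taking
this subspace to $T_0^*X$. This replaces $B_\delta$ by an ellipsoid, denoted by the
same letter, and affects neither exactness nor the Maslov class.

We can now choose a representative such that $\pi:\Lambda\to D$ is a finite map onto a
ball $D\subset X$, with $\pi^{-1}(0)=\{0\}$. We take it relatively compact in a larger
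representative, so that the finiteness properties of subanalytic sets \cite{BM} apply.
Let $m$ be the degree of $\pi$ and let $\Delta\subset D$ be a nowhere dense closed
analytic subset, containing $0$, outside of which $\pi$ is a covering.

On a resolution of $\Lambda$, the form $\alpha$ is closed and vanishes on the fibre
over $0$. This fibre is connected and is a deformation retract of a neighborhood.
Hence, after shrinking $D$, there is a continuous subanalytic function $f$ on $\Lambda$
with $f(0)=0$ and $df=\Re\alpha$ on $\Lambda\setminus\{0\}$. Locally on
$D\setminus\Delta$, the variety $\Lambda$ is the disjoint union of the graphs of
$df_1,\dots,df_m$, where the branches $f_i$ of $f$ are pluriharmonic. Set
$$ D^\circ=\{x\in D\setminus\Delta\ |\ f_1(x),\dots,f_m(x)\text{ are distinct}\}. $$
Since $d(f_i-f_j)\neq0$ for $i\neq j$, the set $D\setminus D^\circ$ has real dimension
at most $2n-1$.

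\subsection{Chords and their indices}

For a pair $c=(p,p')$ of points $p=(x;\xi)$ and $p'=(x;\xi')$ of $\Lambda$ with the
same projection, set
$$ \eta(c)=\xi'-\xi,\qquad w(c)=f(p')-f(p). $$
Over $D\setminus\Delta$ we regard $w$ locally as a function of $x$, so that
$dw=\eta$.

Let $u$ be a real linear form on $X$ of norm less than $1/2$, and set
$$ \rho(x)=|x|+u(x),\qquad X_r=\{\rho<r\},\qquad S_r=\{\rho=r\}. $$
The sets $X_r$ are convex. Outside $0$ the function $\rho$ is strictly
plurisubharmonic and has no critical point.

\begin{defi}
A \textbf{chord} over $S_r$ is a pair $c=(p,p')$ with $p\neq p'$, lying over a point
$x\in S_r$, such that $\eta(c)=\lambda\,d\rho(x)$ for some real number $\lambda$.
Necessarily $\lambda\neq0$.
\end{defi}

The next proposition combines an argument with curves in the style of Milnor \cite{Mi}
with the index estimate of Andreotti--Frankel \cite{AF}. The Levi form of $S_r$ alone
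would give bounds weaker by one, and these would not suffice below.

\begin{prop}\label{chords}
One can choose $u$ and $r_0>0$ so that for $0<r\leq r_0$ the following hold.
\begin{itemize}
\item[(i)] There are finitely many chords over $S_r$, and they lie over $D^\circ$.
\item[(ii)] At each chord, $w$ is non-zero and has the sign of $\lambda$.
\item[(iii)] At each chord, $w|_{S_r}$ has a non-degenerate critical point. The number
of positive eigenvalues of its Hessian is at most $n-1$ if $w>0$, and at least $n$ if
$w<0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $P$ be the subanalytic set of pairs $(p,p')$ with $\pi(p)=\pi(p')$ and $p\neq p'$.
Its part $P^\circ$ over $D^\circ$ is a manifold of dimension $2n$. The rest is a finite
union of subanalytic manifolds of smaller dimension. By Sard's theorem we can choose
$u$ to be a regular value of
$$ P\times(\R\setminus\{0\})\lra(\R^{2n})^*,\qquad
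   (c,\lambda)\mapsto\eta(c)/\lambda-d|x|, $$
on each of these pieces. The fibre $\Gamma$ over $u$ is the set of chords. It is a
bounded subanalytic set, which is a smooth curve over $D^\circ$ and has finitely many
other points. No point of $\Gamma$ lies over $0$. Hence for $r_0$ small,
$\Gamma\cap\{\rho\leq r_0\}$ lies over $D^\circ$ and is a finite disjoint union of
arcs, each mapped diffeomorphically onto $(0,r_0]$ by $\rho$. This proves (i).

Parametrize such an arc by $r=\rho$, and denote $d/dr$ by a dot. As $r\to0$, both $p$
and $p'$ tend to $0$, so $\lambda$ and $w$ tend to $0$. The function $\lambda(r)$ is
subanalytic and does not vanish. After shrinking $r_0$, its derivative $\dot\lambda$ is
therefore non-zero and has the sign of $\lambda$. Moreover
$\dot w=\eta(\dot x)=\lambda$, which proves (ii).

To prove (iii), let $h$ be the Hessian of $w-\lambda(r)\rho$ at $x(r)$, for fixed $r$.
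The Hessian of $w|_{S_r}$ is the restriction of $h$ to $T_xS_r$. Differentiating
$dw=\lambda\,d\rho$ along the arc gives
\begin{equation}\label{hessian}
 h(\dot x,\,\cdot\,)=\dot\lambda\,d\rho .
\end{equation}
So the decomposition $T_xX=T_xS_r\oplus\R\dot x$ is orthogonal for $h$, and
$h(\dot x,\dot x)=\dot\lambda$. If $v\in T_xS_r$ is in the kernel of $h|_{T_xS_r}$, then
$h(v,\cdot)=0$. Since $u$ is a regular value, this means that $(v,0)$ is tangent to
$\Gamma$. As $\rho$ is a coordinate on $\Gamma$, we get $v=0$.

Suppose that $\lambda>0$. Since $w$ is pluriharmonic and $\rho$ is strictly
plurisubharmonic, $h(v,v)+h(iv,iv)<0$ for all $v\neq0$. A subspace on which $h$ is
positive thus contains no complex line, and has real dimension at most $n$. By
\eqref{hessian}, $\dot x$ is a positive vector orthogonal to $T_xS_r$. Hence
$h|_{T_xS_r}$ has at most $n-1$ positive eigenvalues. The case $\lambda<0$ follows by
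exchanging $p$ and $p'$, because $\dim S_r=2n-1$.
\end{proof}

We shrink $r_0$ so that $\rho\circ\pi$ has no critical point on
$\Lambda\cap\{0<\rho\leq r_0\}$, and we fix $0<r_1<r_2<r_3<r_0$. We take $\delta$ so
small that $\pi(B_\delta)\subset X_{r_1}$.

A filling $L$ extends to a Lagrangian submanifold
$\widetilde L=L\cup(\Lambda\setminus B_\delta)$ of $T^*X_{r_0}$, proper over $X_{r_0}$.
Since $Y$ is connected, $\Re\alpha$ has a primitive on $\widetilde L$ which equals $f$
outside $B_\delta$. We denote it again by $f$, and we use the notations $\eta$ and $w$
for pairs of points of extended fillings.

By a \textbf{ball} we shall mean a set $U=X_r$, and by a \textbf{shell} a set
$\Omega=\{r'<\rho<r\}$, where $r_1<r'<r<r_2$. A subscript $U$ or $\Omega$ denotes the
part of a Lagrangian lying over that set.

\begin{lemma}\label{pairs}
The pair $(\widetilde L_U,\Lambda_\Omega)$ is homotopy equivalent to $(L,Y)$, by an
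equivalence whose restriction $\Lambda_\Omega\simeq Y$ does not depend on $L$. The same
holds for $r=r_3$.
\end{lemma}

\begin{proof}
The sets $\Lambda\cap\{0<\rho<r\}$ and the sets $\Lambda\cap B_\delta\setminus\{0\}$
are two fundamental systems of product neighborhoods of the same end. Hence the
inclusions of $Y$ and of $\Lambda_\Omega$ in $\Lambda_U\setminus\{0\}$ are homotopy
equivalences. So is the inclusion of $A=\Lambda_U\setminus\operatorname{Int}B_\delta$,
which is obtained by removing a collar. Therefore both inclusions
$(L,Y)\subset(\widetilde L_U,A)\supset(\widetilde L_U,\Lambda_\Omega)$ are homotopy
equivalences.
\end{proof}

\section{Quantization of fillings}

In Sections 3 and 4 all fillings are graded. The ring $k$ is $\F_2$ or $\Z$, and in the
second case the fillings are assumed to be spin.

\subsection{Existence of the sheaves}

Let $(t;\tau)$ be the coordinates on $T^*\R$. The Legendrian lift of $\widetilde L$ is
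identified with the conic Lagrangian
$$ \widehat L=\big\{(x,t;\tau\xi,\tau)\ |\ (x;\xi)\in\widetilde L,\ t=-f(x;\xi),\
   \tau>0\big\}. $$

\begin{prop}\label{quantization}
There is a simple microsheaf $\mathcal M$ on the part of $\widehat L$ over $X_{r_2}$
with the following property. For every local system $V$ of $k$-modules on $L$ there is
a complex $F_V$ on $X_{r_2}\times\R$ such that
\begin{itemize}
\item[(i)] outside the zero section, $\SS(F_V)$ is contained in $\widehat L$,
\item[(ii)] $F_V$ vanishes for $t\ll0$,
\item[(iii)] the microsheaf defined by $F_V$ is $\mathcal M\otimes V$.
\end{itemize}
\end{prop}

\begin{proof}
We first pass to a closed Legendrian. Let $\phi:S^{2n}\to\overline{X}_{r_3}$ be a fold
map which sends each open hemisphere diffeomorphically onto $X_{r_3}$. Since $r_3$ is a
regular value of $\rho\circ\pi$, the map $\phi$ is transverse to
$\pi|_{\widetilde L}$. So the pull-back of $\widehat L$ is an immersed Legendrian
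$K\subset J^1S^{2n}$. A double point would be a chord over $S_{r_3}$ with $w=0$. By
Proposition \ref{chords} (ii), $K$ is embedded.

As a manifold, $K$ is the double of $\widetilde L\cap\{\rho\leq r_3\}$ along its
connected boundary. Hence it has zero Maslov class, it is spin if $L$ is, and $V$
extends to it. Apply Theorem \ref{doubling} and restrict to one hemisphere. We obtain
$\mathcal M$ and a complex $G$ on $X_{r_3}\times\R$, zero for $t\ll0$, which defines
$\mathcal M\otimes V$ on $\widehat L$. Outside the zero section its micro-support lies
in the disjoint union of $\widehat L$ and its translate by some $\varepsilon>0$ in the
variable $t$.

It remains to move this translate away. Choose a non-increasing smooth function
$\chi(\rho)$, equal to $1$ for $\rho\leq r_2$ and to $0$ near $r_3$. For $s\geq0$ set
$b_s=\varepsilon+s\chi(\rho)$ and
$$ K_s=\big\{(x,t+b_s(x);\tau(\xi-db_s),\tau)\ |\ (x,t;\tau\xi,\tau)\in\widehat L\big\}.$$
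A point of $\widehat L\cap K_s$ would give a pair $(p,p')$ of points of $\widetilde L$
with
$$ w=b_s>0,\qquad \eta=s\chi'(\rho)\,d\rho . $$
If $\eta=0$, then $p=p'$ and $w=0$, which is absurd. If $\eta\neq0$, then $\rho>r_2$
and $(p,p')$ is a chord with $\lambda<0$ and $w>0$. This contradicts Proposition
\ref{chords} (ii).

So $K_s$ is a compactly supported Legendrian isotopy in the complement of $\widehat L$.
For $s$ in a bounded interval it extends to a compactly supported contact isotopy which
is the identity near $\widehat L$. Theorem \ref{gks} gives complexes $G_s$ with the
same properties as $G$, the translate being replaced by $K_s$. Over $X_{r_2}$ the front
of $\widehat L$ lies in $\{t<T\}$ for some $T$, while the front of $K_s$ lies in
$\{t>T+1\}$ for $s$ large. Restrict $G_s$ to $X_{r_2}\times(-\infty,T+1)$ and identify
this interval with $\R$ by a diffeomorphism which is the identity for $t\leq T$. This
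gives $F_V$.
\end{proof}

\subsection{Structure over a shell}

Over $\{r_1<\rho<r_2\}$, the set $\Lambda\setminus\pi^{-1}(\Delta)$ is the complement of
a nowhere dense analytic subset in a connected complex manifold. It is therefore
connected, and the microstalks of $\mathcal M$ at its points all lie in the same
degree. We shift $\mathcal M$ so that this degree is $0$.

Near a point of $D^\circ\cap\{r_1<\rho<r_2\}$, the front of $\widehat L$ consists of the
disjoint graphs $t=-f_i(x)$. There $F_V$ is an iterated extension of the sheaves
\begin{equation}\label{pieces}
 (V_i)_{\{t\geq-f_i(x)\}},\qquad i=1,\dots,m,
\end{equation}
where $V_i$ is the stalk of $V$ on the $i$-th sheet.

For $t\gg0$ the complex $F_V$ is locally constant. It is thus the inverse image of a
constant complex $E(F_V)$ on $X_{r_2}$. By \eqref{pieces}, $E(F_V)$ is concentrated in
degree $0$, and it is free of rank $m$ if $V$ is free of rank one.

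\section{Morphisms between quantizations}

Let $F$ be the quantization of a filling $L$ with a local system which is free of rank
one. Let $G$ be the quantization of a filling $L'$ with an arbitrary local system.

\subsection{The sheaf of morphisms to the translates}

As in \cite{T}, we consider morphisms from $F$ to all the translates of $G$ at once. On
$X_{r_2}\times\R\times\R$ define
$$ q_1(x,t,a)=(x,t),\qquad q_2(x,t,a)=(x,t-a),\qquad q_3(x,t,a)=(x,a), $$
and set
$$ \mathcal K=\rhom(q_1^{-1}F,q_2^{-1}G),\qquad \mathcal H=\Dr q_{3*}\mathcal K. $$

The micro-supports of $q_1^{-1}F$ and $q_2^{-1}G$ meet only in the zero section. Locally
in $(x,a)$, the complex $\mathcal K$ is zero for $t\ll0$ and constant for $t\gg0$. We
may therefore cut it off at $t\leq T$ and treat $q_3$ as a proper map. By Proposition
\ref{estimates}, outside the zero section
\begin{equation}\label{ssH}
 \SS(\mathcal H)\subset\big\{(x,w(c);\tau\eta(c),-\tau)\ |\
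 c\in\widetilde L\times_X\widetilde L',\ \tau>0\big\}.
\end{equation}

Let $M$ be a $k$-module. If we replace $F$ by $k_{\{t\geq-f_i\}}$ and $G$ by
$M_{\{t\geq-f_j\}}$, then $\mathcal K$ becomes $M_{\{t>-f_i,\ t\geq a-f_j\}}$, and
$\mathcal H$ becomes
\begin{equation}\label{piecesH}
 M_{\{a>f_j(x)-f_i(x)\}}.
\end{equation}
By \eqref{pieces}, over a neighborhood of a point of $D^\circ$ in a shell, $\mathcal H$
is an iterated extension of such sheaves.

Restriction to $t\gg0$ gives a morphism from $\mathcal H$ to the constant sheaf with
stalk $\operatorname{Hom}(E(F),E(G))$. It is an isomorphism for $a\gg0$, and
$\mathcal H$ vanishes for $a\ll0$. Indeed, $\mathcal H$ is locally constant for
$|a|\gg0$ by \eqref{ssH}, and both statements can be checked over one point by
\eqref{piecesH}.

Let $W$ be a ball or a shell. \emph{If $W$ is a ball, we assume that $L=L'$.} The
non-zero covectors in \eqref{ssH} have a non-zero last component, so $\partial W\times\R$
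is non-characteristic for $\mathcal H$. Hence the restrictions of $\mathcal H$ to
$W\times\R$ and to $\overline W\times\R$ have the same direct image on $\R$. We denote
it by $\mathcal H_W$.

\begin{lemma}\label{ssHW}
The micro-support of $\mathcal H_W$ is contained in the union of the zero section and
finitely many half-lines $\{a\}\times\R_{<0}$, where
\begin{itemize}
\item[(i)] $a=0$, or
\item[(ii)] $a>0$ is the value of $w$ at a chord over the outer sphere $S_r$, or
\item[(iii)] $W$ is a shell and $a<0$ is the value of $w$ at a chord over the inner
sphere $S_{r'}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{ssH} and Proposition \ref{estimates}, a non-zero covector comes from a pair
$c$ with $a=w(c)$ and $-\eta(c)\in\SS(k_{\overline W})$. If $\eta(c)=0$, the two points
of $c$ coincide, and $a=0$ because the two primitives agree over $\overline W$.
Otherwise $c$ is a chord over $S_r$ with $\lambda>0$ or a chord over $S_{r'}$ with
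$\lambda<0$. We conclude by Proposition \ref{chords} (i) and (ii).
\end{proof}

\subsection{The degrees of the jumps}

By Lemma \ref{ssHW}, the stalk of $\mathcal H_W$ at $a$ is isomorphic to the stalk just
to the left of $a$, and it maps to the stalk $(\mathcal H_W)_{a+}$ just to the right.
We call the cone of this map the \textbf{jump} at $a$:
$$ J_a=(\RG_{(-\infty,a]}\mathcal H_W)_a[1]. $$

\begin{lemma}\label{jumps}
The cohomology of $J_a$ lies in degrees $\leq n-1$ if $a>0$, and in degrees $\geq n$ if
$a<0$.
\end{lemma}

\begin{proof}
Fix $a_0\neq0$. Since $\overline W$ is compact, $J_{a_0}$ is the complex of sections
over $\overline W\times\{a_0\}$ of
$$ \RG_{\{a\leq a_0\}}(\mathcal H\otimes k_{\overline W\times\R})[1]. $$
By the proof of Lemma \ref{ssHW}, only the stalks at finitely many points $(x_0,a_0)$
are non-zero. Each such $x_0$ lies in $D^\circ$ and on a boundary sphere $S$. It is
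enough to bound these stalks when $\mathcal H$ is replaced by one of the sheaves
$M_{\{a>w(x)\}}$ of \eqref{piecesH}.

For this sheaf the stalk vanishes unless $w$ defines a chord at $x_0$ of the kind
described in Lemma \ref{ssHW}, with $w(x_0)=a_0$. In that case we may replace
$k_{\overline W}$ by $k_S$. Indeed, the conormal vectors in $\SS(k_W)$ have the opposite
sign, so $k_W$ contributes nothing. On $S\times\R$ we have the exact sequence
$$ 0\lra M_{\{a>w\}}\lra M_{S\times\R}\lra M_{\{a\leq w\}}\lra0. $$
It identifies the stalk with $\RG(N,N\cap\{w>a_0\};M)$, for a small neighborhood $N$ of
$x_0$ in $S$. This is $M[-j]$, where $j$ is the number of positive eigenvalues of the
Hessian of $w|_S$. Now apply Proposition \ref{chords} (iii).
\end{proof}

\subsection{Morphisms over balls and shells}

We write $F|_W$ for $F|_{W\times\R}$. Let $i$ denote the inclusion of $\{a=0\}$ in any
of our spaces. Since $q_2$ is a submersion and $q_2\circ i=\mathrm{id}$, we have
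$i^!\mathcal K[1]\simeq\rhom(F,G)$. For a complex on $\R$ whose micro-support is as in
Lemma \ref{ssHW}, the functor $i^![1]$ computes the stalk just to the right of $0$.
Hence
\begin{equation}\label{homzero}
 \RHom(F|_W,G|_W)\simeq i^!\mathcal H_W[1]\simeq(\mathcal H_W)_{0+}.
\end{equation}
We regard $\mu hom(F,G)$, outside the zero section, as a complex on $\widetilde L$.

\begin{prop}\label{comparison}
Consider the natural morphism
$$ \RHom(F|_W,G|_W)\lra\RG(\widetilde L_W;\mu hom(F,G)). $$
\begin{itemize}
\item[(i)] If $W$ is a ball and $L=L'$, it is an isomorphism.
\item[(ii)] If $W$ is a shell, it is an isomorphism on $H^j$ for $j\leq n-2$, and in
particular on $H^0$.
\end{itemize}
\end{prop}

\begin{proof}
The map $(q_1,q_2)$ embeds $X_{r_2}\times\R\times\R$ in $(X_{r_2}\times\R)^2$ as the
submanifold $\{x=x'\}$, and it sends $\{a=0\}$ onto the diagonal. This submanifold is
non-characteristic for the external $\rhom$ of $F$ and $G$, because the non-zero
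covectors in their micro-supports have $\tau\neq0$. So Sato's triangle
\eqref{sato} takes the form
$$ i^{-1}\mathcal K\lra\rhom(F,G)\lra\Dr\dot\pi_*\mu hom(F,G)\overset{+1}{\lra} $$
(compare the Sato--Sabloff sequence of \cite{KL}). The fibre of the morphism in the
statement is therefore $\RG(W;i^{-1}\mathcal H)$. This is the homotopy limit of the
complexes $(\mathcal H_{W'})_0$, where $W'$ runs through an increasing sequence of
balls, or of shells, which are relatively compact in $W$ and exhaust it.

Since $\mathcal H_{W'}$ vanishes for $a\ll0$, the complex $(\mathcal H_{W'})_0$ is an
iterated extension of the jumps at negative values of $a$. For a ball there are none,
by Lemma \ref{ssHW}. For a shell they lie in degrees $\geq n$ by Lemma \ref{jumps}, and
then so does the homotopy limit.
\end{proof}

\begin{prop}\label{amplitude}
If $U$ is a ball and $L=L'$, then $H^j\RHom(F|_U,G|_U)=0$ for $j>n$.
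\end{prop}

\begin{proof}
For $a\gg0$ the stalk $(\mathcal H_U)_a=\operatorname{Hom}(E(F),E(G))$ lies in degree
$0$. The cone of $(\mathcal H_U)_{0+}\to(\mathcal H_U)_a$ is an iterated extension of
jumps at positive values, so it lies in degrees $\leq n-1$. Now use \eqref{homzero}.
\end{proof}

\begin{prop}\label{square}
Let $U=X_r$ be a ball and $\Omega=\{r'<\rho<r\}$ a shell. Restriction to $\Omega$ and
restriction to $t\gg0$ give a homotopy cartesian square of dg algebras
$$ \xymatrix{
 \REnd(F|_U)\ar[r]\ar[d] & \REnd(F|_\Omega)\ar[d]\\
 \REnd(E(F)|_U)\ar[r] & \REnd(E(F)|_\Omega). } $$
\end{prop}

\begin{proof}
It suffices to check this for the underlying complexes. Take $G=F$. By
\eqref{homzero}, the square is obtained by applying $i^![1]$ to a square of complexes on
$\R$, whose upper row is $\mathcal H_U\to\mathcal H_\Omega$ and whose lower row is
constant. Let $\Phi$ be the total fibre of that square. Its micro-support is as in
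Lemma \ref{ssHW}, and it vanishes for $a\gg0$, where both vertical arrows are
isomorphisms.

The fibre of the upper row is the direct image of
$\mathcal H\otimes k_{X_{r'}\times\R}$. A non-zero covector in its micro-support comes
from a pair with $\eta=0$, or from a chord over $S_{r'}$ with $\lambda<0$. By
Proposition \ref{chords} (ii), it lies over $a\leq0$. Hence $\Phi$ is locally constant
on $\{a>0\}$, so it is zero there, and $i^!\Phi[1]\simeq\Phi_{0+}=0$.
\end{proof}

\section{The topology of graded fillings}

In this section $k=\F_2$, or else $k=\Z$, $n\geq3$ and $Y$ is spin.

\subsection{The vanishing theorem}

\begin{thm}\label{vanishing}
Let $L$ be a graded filling of $Y$ and $V$ a local system of $k$-modules on $L$, of any
rank. Then
$$ H^j(L;V)=0\ \text{ for }j>n,\qquad H_j(L,Y;V)=0\ \text{ for }j<n. $$
Moreover $\pi_1(Y)\to\pi_1(L)$ is surjective. If $n\geq3$, then
$H^1(L;\F_2)\to H^1(Y;\F_2)$ is bijective, and $L$ is spin whenever $Y$ is.
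\end{thm}

\begin{proof}
First let $k=\F_2$. We have $\mu hom(F_k,F_V)\simeq V$. Lemma \ref{pairs} and
Proposition \ref{comparison} (i) give
$$ \RG(L;V)\simeq\RHom(F_k|_U,F_V|_U). $$
The first vanishing follows from Proposition \ref{amplitude}, and the second from
Lefschetz duality.

Take $V=\F_2[\pi_1(L)]$. The vanishing of $H_1(L,Y;V)$ shows that the inverse image of
$Y$ in the universal cover of $L$ is connected. This is the surjectivity on fundamental
groups. If $n\geq3$, then $H^1(L,Y;\F_2)=H^2(L,Y;\F_2)=0$. So restriction to $Y$ is
bijective on $H^1$ and injective on $H^2$, and $w_2(L)$ vanishes if $w_2(Y)$ does.

In the case $k=\Z$ we now know that $L$ is spin, so the first paragraph applies over
$\Z$.
\end{proof}

\subsection{The uniqueness theorem}

\begin{prop}\label{rigidity}
Let $L,L'$ be graded fillings of $Y$ and let $\Omega$ be a shell. There are
quantizations $F$ of $L$ and $F'$ of $L'$, with local systems free of rank one, such
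that $F|_\Omega\simeq F'|_\Omega$.
\end{prop}

\begin{proof}
Begin with the trivial local systems. Over $\Omega$, both $F$ and $F'$ are simple along
the same Legendrian, with the normalization of Section 3.2. So $\mu hom(F,F')$ is a
local system of rank one on $\Lambda_\Omega$, placed in degree $0$. If $k=\F_2$, it is
trivial. If $k=\Z$, it is classified by an element of $H^1(Y;\F_2)$, which extends to
$L'$ by Theorem \ref{vanishing}. After changing the local system on $L'$, it is trivial
in this case too.

By Proposition \ref{comparison} (ii), a generating section of $\mu hom(F,F')$ comes from
a morphism $\varphi:F|_\Omega\to F'|_\Omega$. This morphism is a microlocal isomorphism
at every point of the Legendrian. Its cone thus has micro-support in the zero section,
so it is locally constant. Since the cone vanishes for $t\ll0$, it is zero.
\end{proof}

\begin{thm}\label{uniqueness}
Let $L,L'$ be graded fillings of $Y$. There is an equivalence of dg algebras
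$$ C^*(L;k)\simeq C^*(L';k) $$
which commutes up to homotopy with the restrictions to $C^*(Y;k)$. In particular $L$ and
$L'$ have isomorphic cohomology rings and isomorphic intersection forms over $k$.
\end{thm}

\begin{proof}
Let $U,\Omega$ be as in Proposition \ref{square}, and let $F,F',\varphi$ be as in
Proposition \ref{rigidity}. The isomorphism $\varphi$ induces an isomorphism
$E(F)|_\Omega\simeq E(F')|_\Omega$. These are constant sheaves in degree $0$ and
$\Omega$ is connected, so this isomorphism extends to $U$. Thus the pairs
$(E(F)|_U,F|_\Omega)$ and $(E(F')|_U,F'|_\Omega)$ are isomorphic, compatibly with the
identifications of their two members over $\Omega$ for $t\gg0$. Proposition
\ref{square} now gives an equivalence
$$ \REnd(F|_U)\simeq\REnd(F'|_U) $$
lying over conjugation by $\varphi$.

Since $F$ is simple, the unit $k_{\widetilde L}\to\mu hom(F,F)$ is an isomorphism of
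sheaves of algebras. So microlocalization gives a commutative square of dg algebras
$$ \xymatrix{
 \REnd(F|_U)\ar[r]^{\sim}\ar[d] & C^*(\widetilde L_U;k)\ar[d]\\
 \REnd(F|_\Omega)\ar[r] & C^*(\Lambda_\Omega;k), } $$
whose upper arrow is an equivalence by Proposition \ref{comparison} (i). The same holds
for $F'$. Conjugation by $\varphi$ preserves the unit of the sheaf $\mu hom$, so it
induces the identity of $C^*(\Lambda_\Omega;k)$. The first statement follows from Lemma
\ref{pairs}.

Passing to the fibres of the restriction maps, we get an isomorphism
$H^*(L,Y;k)\simeq H^*(L',Y;k)$ of modules over the cohomology rings, compatible with the
exact sequences of the pairs. If $L$ and $L'$ are oriented so as to induce the same
orientation of $Y$, this identifies the intersection forms.
\end{proof}

\subsection{Homotopy type and diffeomorphism type}

\begin{cor}\label{types}
Let $n\geq3$, let $Y$ be simply connected and spin, and let $L,L'$ be graded fillings of
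$Y$.
\begin{itemize}
\item[(i)] $L$ and $L'$ are simply connected and have the same rational homotopy type.
\item[(ii)] If $L$ is $(n-1)$-connected, then $L$ and $L'$ are homotopy equivalent to the
same bouquet of $n$-spheres. This hypothesis holds when $Y$ is a homotopy sphere.
\item[(iii)] If $L$ is $(n-1)$-connected and $n\equiv0,4,6\pmod8$, then $L$ and $L'$ are
diffeomorphic.
\end{itemize}
\end{cor}

\begin{proof}
(i) Simple connectivity follows from Theorem \ref{vanishing}. By \cite{CPRW}, two
commutative dg algebras over $\mathbb Q$ which are quasi-isomorphic as associative dg
algebras are quasi-isomorphic as commutative dg algebras. Apply this to Sullivan's
algebras of forms, using Theorem \ref{uniqueness}.

(ii) By Theorem \ref{vanishing}, the reduced integral homology of $L$ is free and
concentrated in degree $n$. By Theorem \ref{uniqueness}, $L'$ has the same homology.
Both are simply connected, so the theorems of Hurewicz and Whitehead apply. If $Y$ is a
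homotopy sphere, then $H_j(L)\simeq H_j(L,Y)=0$ for $0<j<n$.

(iii) By (ii) and Smale's theorem \cite{Sm}, $L$ and $L'$ are obtained from a $2n$-disc by
attaching $n$-handles. By Wall \cite{Wa}, such a manifold is determined by its
intersection form and by the map $H_n\to\pi_{n-1}SO(n)$ which gives the normal bundles
of embedded spheres. For $n$ even, an element of $\pi_{n-1}SO(n)$ is determined by its
Euler number and its image in $\pi_{n-1}SO$. The Euler number is the self-intersection
number. The stable class is that of the tangent bundle of the filling, whose
complexification is trivial because the filling is Lagrangian in $\R^{4n}$. Now
$\pi_{n-1}SO\to\pi_{n-1}U$ is injective for $n\equiv0\pmod4$, and $\pi_{n-1}SO=0$ for
$n\equiv6\pmod8$. So the stable class vanishes, and Theorem \ref{uniqueness} gives the
result.
\end{proof}

\section{Examples from hypersurface singularities}

\subsection{The singularities}

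Write $x=(x_1,x')$. Let $g(x')$ be a holomorphic germ with $g(0)=0$ and an isolated
critical point at $0$, of Milnor number $\mu\geq1$. Set $q(x)=x_1^2+g(x')$ and
$$ \Lambda_g=\big\{(x;y\,dq(x))\ |\ y\in\C,\ y^2=q(x)\big\}. $$
This is the Lagrangian defined by the generating function $yq(x)-y^3/3$, with auxiliary
variable $y$. The map from the hypersurface $\{y^2=q\}$ onto $\Lambda_g$ is finite and
injective, and it is an immersion outside $0$. So $\Lambda_g$ is an irreducible
Lagrangian germ with an isolated singularity. Its link $Y_g$ is that of the hypersurface
$\{y^2=q\}$. In particular $Y_g$ is stably parallelizable and $(n-2)$-connected
\cite{Mi}.

\subsection{The fillings}

We use the perturbation which wrinkles a Lefschetz singularity in \cite{Le}.

\begin{prop}\label{example}
The link $Y_g$ has a graded filling with the integral homology of a bouquet of $3\mu$
spheres of dimension $n$.
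\end{prop}

\begin{proof}
Choose a set $Q=\{|x_1|\leq b_1,\ |x'|\leq b_2\}$ with $0<b_1\ll b_2\ll1$. Choose a
cut-off function $\chi(x)$, equal to $1$ near $Q$, such that the part of $\Lambda_g$
over its support lies in the interior of $B_\delta$. For $\varepsilon>0$ small, set
$$ q_\varepsilon(x)=q(x)+2\varepsilon\chi(x)\bar x_1,\qquad
   L=\big\{(x;\Re(y\,dq_\varepsilon(x)))\ |\ y^2=q_\varepsilon(x)\big\}\cap B_\delta .$$
Since $q$ is a submersion outside $0$, the critical points of $q_\varepsilon$ lie in
$Q$. They are the points with $x'=0$ and $x_1=\varepsilon e^{i\theta}$. At such a point
the image of $dq_\varepsilon$ is the real line $\R e^{i\theta/2}$, and
\begin{equation}\label{deltoid}
 e^{i\theta}q_\varepsilon=\varepsilon^2(2+e^{3i\theta}).
\end{equation}

In particular $0$ is a regular value of $q_\varepsilon$, hence of $q_\varepsilon-y^2$.
So the real generating function $\Re(yq_\varepsilon-y^3/3)$ defines an exact Lagrangian
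immersion with image $L$. A double point would be a pair $(x,\pm y)$ with $y\neq0$ and
$\Re(y\,dq_\varepsilon)=0$. Then $x$ would be a critical point and $ye^{i\theta/2}$ would
be purely imaginary. But the square of this number is \eqref{deltoid}, which has
positive real part. Hence $L$ is embedded, and it is a filling of $Y_g$.

The projection $L\to X$ is a local diffeomorphism outside the submanifold $\{y=0\}$,
which has codimension $2$. Every loop can be moved off this submanifold, so the Maslov
class is zero.

Let $L_Q$ be the part of $L$ over $Q$. Its projection to the disc $\{|x_1|\leq b_1\}$ is
the pull-back of the Milnor fibration of $y^2-g(x')$ by the map
$x_1\mapsto x_1^2+2\varepsilon\bar x_1$. This map has four zeros, namely $0$ and three
points of modulus $2\varepsilon$, and it is a local diffeomorphism at each of them. So
$L_Q$ is homotopy equivalent to the union of four cones on the Milnor fibre. That fibre
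is a bouquet of $\mu$ spheres of dimension $n-1$, so $L_Q$ is a bouquet of $3\mu$ spheres
of dimension $n$.

Finally, outside the interior of $Q$ the hypersurface $\{y^2=q\}$ is smooth and
transverse to the faces of $Q$. For $\varepsilon$ small it is isotopic there to
$\{y^2=q_\varepsilon\}$. By excision
$$ H_*(L,L_Q)\simeq H_*(\Lambda_g\cap B_\delta,(\Lambda_g)_Q), $$
and the right side is zero because both spaces are contractible.
\end{proof}

\begin{thm}\label{examples}
Let $n\geq3$. The link $Y_g$ has graded fillings, and each of them is homotopy equivalent
to a bouquet of $3\mu$ spheres of dimension $n$. If $n\equiv0,4,6\pmod8$, they are all
diffeomorphic.
\end{thm}

\begin{proof}
The link is simply connected and spin. The filling of Proposition \ref{example} is simply
connected by Theorem \ref{vanishing}, hence $(n-1)$-connected. Apply Corollary
\ref{types}.
\end{proof}

\begin{remark}
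Take $n\geq3$ and $g=x_2^{a_2}+\dots+x_n^{a_n}$, with odd pairwise coprime exponents
$a_i\geq3$. Then $Y_g$ is a homotopy sphere, by Brieskorn's criterion \cite{Br}. It is
Legendrian in the standard $S^{4n-1}$ by Remark \ref{legendrian}. Every graded filling of
it has middle Betti number $3\prod(a_i-1)$. These are the Legendrian spheres announced
in the abstract.
\end{remark}

\appendix

\section{Results from microlocal sheaf theory}

We work with the dg enhancement of the derived category of sheaves of $k$-modules, as in
\cite{NS,KL}. The conventions are those of \cite{KS}. In particular the micro-support
of the constant sheaf on a closed domain with smooth boundary points inward, and that of
the constant sheaf on an open domain points outward.

\subsection{The micro-support}

\begin{prop}[{\cite[Section 5.4]{KS}}]\label{estimates}
Let $F,G$ be bounded complexes on a manifold.
\begin{itemize}
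\item[(i)] If $\SS(F)\cap\SS(G)$ lies in the zero section, then
$\SS(\rhom(F,G))\subset\SS(G)-\SS(F)$. If moreover $F$ is cohomologically constructible,
then $\rhom(F,G)\simeq\rhom(F,k)\otimes G$.
\item[(ii)] If $\SS(F)\cap(-\SS(G))$ lies in the zero section, then
$\SS(F\otimes G)\subset\SS(F)+\SS(G)$.
\item[(iii)] Let $h$ be a smooth map, proper on the support of $F$. A covector lies in
$\SS(\Dr h_*F)$ only if its pull-back at some point of the fibre lies in $\SS(F)$.
\item[(iv)] The micro-support commutes with inverse images by submersions. It lies in the
zero section if and only if the complex is locally constant.
\end{itemize}
\end{prop}

For $F,G$ on a manifold $N$, Sato's triangle \cite[Sections 4.3 and 4.4]{KS} is
\begin{equation}\label{sato}
 \rhom(\mathrm{pr}_1^{-1}F,\mathrm{pr}_2^{-1}G)|_{\text{diagonal}}\lra\rhom(F,G)\lra
 \Dr\dot\pi_*\mu hom(F,G)\overset{+1}{\lra},
\end{equation}
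where $\dot\pi$ is the projection to $N$ of the complement of the zero section.

\subsection{Microsheaves on a Legendrian}

We identify $J^1N$ with the part $\{\tau>0\}$ of the cosphere bundle of $N\times\R$. A
Legendrian submanifold $K\subset J^1N$ carries a stack of dg categories of microsheaves
\cite{G,NS}. A complex whose micro-support is contained in $K$ near $K$ defines a
microsheaf on $K$. This is functorial, and the sheaf of morphisms between two such
microsheaves is $\mu hom$.

Where the front of $K$ is a graph $t=-f(x)$, every microsheaf is locally defined by
$M_{\{t\geq-f\}}$ for a complex $M$, called its microstalk. A simple microsheaf is one of
microlocal rank one. Its microstalks are shifts of $k$. Two simple microsheaves are
locally isomorphic up to a shift, and $\mu hom$ between them is a shifted local system of
rank one.

\begin{thm}[{Guillermou \cite[Part 10 and Section 12.1]{G}; see also \cite{NS,KL}}]
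\label{doubling}
Let $N$ be a closed manifold and $K\subset J^1N$ a closed Legendrian submanifold with zero
Maslov class. Let $k=\F_2$, or let $k=\Z$ with $N$ and $K$ spin.
\begin{itemize}
\item[(i)] There is a simple microsheaf $\mathcal M$ on $K$. For every local system $V$ on
$K$ one has $\mu hom(\mathcal M,\mathcal M\otimes V)\simeq V$.
\item[(ii)] For $\varepsilon>0$ small, $\mathcal M\otimes V$ is defined by a compactly
supported complex on $N\times\R$. Outside the zero section, its micro-support lies in the
disjoint union of $K$ and its translate by $\varepsilon$ in the variable $t$.
\end{itemize}
\end{thm}

\begin{thm}[Guillermou--Kashiwara--Schapira \cite{GKS}]\label{gks}
Let $\psi_s$ be a compactly supported contact isotopy of the cosphere bundle of a
manifold, and let $G$ be a bounded complex. Then $G$ extends to a family $G_s$, constant
outside a compact set, whose micro-support at infinity is the trace of that of $G$ under
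$\psi_s$. In particular, if $\psi_s$ is the identity near a Legendrian component of the
micro-support, the microsheaf defined by $G_s$ on that component is independent of $s$.
\end{thm}

\end{document}
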